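\documentclass[11pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,esint,mathtools,enumerate}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\loc}{_\mathrm{loc}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Int}{int}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\theoremstyle{remark}
\newtheorem*{Claim}{Claim}
\numberwithin{equation}{section}

\title{Dimension drop on level sets for elliptic systems}
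\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be an elliptic system of any order in an open subset of $\R^N$. We prove that whenever $Au$ is a vector measure, its restriction to the zero set of $u$ is carried by a set of Hausdorff dimension at most $N-\delta$, where $\delta>0$ does not depend on $u$. This contains the locality theorem for the Laplacian on level sets and Bourgain's theorem on harmonic measure, and requires neither a sign nor a maximum principle. We then prove that for $N\ge3$ the drop $\delta$ cannot be bounded below independently of the operator, even for constant coefficients. For suitable second-order elliptic operators $P$ with constant complex coefficients, $Pu$ can be a probability measure of dimension arbitrarily close to $N$ that is concentrated on $\{\nabla u=0\}$.
\end{abstract}

\maketitle

\section{Introduction and main results}

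Suppose that $\Omega\subset\R^N$ is open, $N\ge2$, and that the distributional Laplacian of $u\in L^1\loc(\Omega)$ is a measure. In answer to a question of Brezis, Ambrosio, Ponce and Rodiac~\cite{APR} showed that the absolutely continuous part of $\Delta u$ vanishes almost everywhere on the level sets $\{u=\alpha\}$ and $\{\nabla u=e\}$. This property is also found in work of Marano and Mosconi~\cite{MM}, and a result of Rai\c{t}\u{a}~\cite{Raita} extends it to elliptic systems with constant coefficients. The singular part may well charge a level set, as it does for $u(x)=|x_1|$. We are interested in what remains:
\begin{quote}
\emph{How large can the Hausdorff dimension of the measure be on a level set?}
\end{quote}
The results above do not exclude the value $N$.

One case of this question has a long history, because harmonic measure is the Laplacian of the Green function restricted to its zero set. {\O}ksendal~\cite{Oksendal} proved that it is singular, and Bourgain~\cite{Bourgain} that its dimension is at most $N-\delta_N$ for some $\delta_N>0$; see also \cite{BG,BGcaloric}. The optimal bound is $1$ in the plane, by Jones and Wolff~\cite{JonesWolff}, and exceeds $2$ in $\R^3$, by Wolff~\cite{Wolff}. Very recently, Colbrook and Sadeghi and, independently, Badger and Jain obtained the bound $N-1+\e^{-2}$ in every dimension, and a bound below $2.083$ in $\R^3$; see \cite{BadgerJain} and the account given there. These estimates use positivity, through the maximum principle or subharmonicity, which is not available for general systems or operators of higher order.

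We show that the drop in dimension is a consequence of ellipticity alone. Let
\[
A=\sum_{|\beta|\le k}a_\beta(x)\partial^\beta
\]
be an operator of order $k\ge1$ whose coefficients are smooth real $M'\times M$ matrices in $\Omega$. We assume that, for some $\Lambda\ge 1$,
\begin{equation}\label{eqElliptic}
|\xi|^k|v|\le\Bigl|\sum_{|\beta|=k}\xi^\beta a_\beta(x)v\Bigr|\le\Lambda|\xi|^k|v|
\quad\text{for all $x\in\Omega$, $\xi\in\R^N$, $v\in\R^M$.}
\end{equation}
Overdetermined systems are allowed, and complex systems are included by separating real and imaginary parts. Since we deal with singular measures, the zero set is understood in terms of Lebesgue values:
\[
Z(u)\vcentcolon=\Bigl\{x\in\Omega:\lim_{r\to0}\fint_{B_r(x)}|u|=0\Bigr\}.
\]
We write $\dim$ for the Hausdorff dimension.

\begin{theorem}\label{thmDrop}
There exists $\delta>0$, depending only on $N$, $k$, $M$, $M'$ and $\Lambda$, with the following property. If $A$ satisfies \eqref{eqElliptic} and $u\in L^1\loc(\Omega;\R^M)$ is such that $Au$ is a locally finite vector measure, then there is a Borel set $S$ with
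\[
\dim S\le N-\delta\quad\text{and}\quad |Au|\bigl(Z(u)\setminus S\bigr)=0.
\]
\end{theorem}

Applying the theorem to $u-\varphi$, where $\varphi$ is a constant or any smooth map, one finds a gap in the possible dimensions. On the set where $u$ coincides with $\varphi$, the measure $Au$ is the sum of $A\varphi\dif x$ and a measure of dimension at most $N-\delta$.

For the Laplacian, Theorem~\ref{thmDrop} implies both the level-set theorem of \cite{APR} and Bourgain's theorem, although our value of $\delta$ is far too small to compete with the explicit bounds for harmonic measure. It applies equally to the Lam\'e system, polyharmonic and Dirac operators, and equations with complex coefficients. For general elliptic systems we know of no earlier bound below $N$.

Every second-order scalar elliptic operator with constant real coefficients has principal part $\pm\Delta$ in suitable linear coordinates, so the drop is uniform in this class. In view of \cite{BadgerJain}, one may ask whether it is uniform over all elliptic operators with constant coefficients. Our second result shows that it is not, already for
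\[
P_\epsilon\vcentcolon=\partial_1^2+\dots+\partial_{N-1}^2-(1+\imath\epsilon)\partial_N^2,
\]
which is elliptic for every $\epsilon>0$.

\begin{theorem}\label{thmSharp}
Let $N\ge3$, $\Omega=(-\frac12,\frac12)^N$ and $\delta>0$. For every sufficiently small $\epsilon>0$, there exists $u\in W^{1,1}(\Omega;\mathbb C)$ such that $\mu=P_\epsilon u$ is a probability measure,
\[
\mu\bigl(Z(\nabla u)\bigr)=1,
\]
and $\mu(S)=0$ for every Borel set $S$ with $\dim S\le N-\delta$.
\end{theorem}

The field $v=\nabla u$ then solves the first-order elliptic system
\[
\partial_1v_1+\dots+\partial_{N-1}v_{N-1}-(1+\imath\epsilon)\partial_Nv_N=\mu,\qquad\curl v=0,
\]
with $\mu$ concentrated on $Z(v)$. Hence the dependence of $\delta$ on $\Lambda$ in Theorem~\ref{thmDrop} cannot be removed. For $N\ge3$, the two theorems answer our question in the class of elliptic systems: \emph{the dimension is never $N$, but it can be arbitrarily close to $N$.}

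Elliptic measures of dimension close to $N$ were constructed by Sweezy~\cite{Sweezy}, using rough coefficients. In Theorem~\ref{thmSharp} the coefficients are constant. We do not claim that $u$ itself vanishes $\mu$-almost everywhere, and the construction does not apply in the plane.

The proof of Theorem~\ref{thmDrop} is short. We keep Bourgain's alternative between cubes in which a set has large Hausdorff content everywhere and cubes in which it can be covered efficiently. The counting of scales is in the spirit of mean porosity~\cite{KoskelaRohde}. In place of estimates for Brownian motion, we obtain a Poincar\'e inequality with small constant, which involves no equation. Interior regularity then forces $u$ and $Au$ to vanish to a higher order than is possible at a typical point of a measure.

Theorem~\ref{thmSharp} takes more work. It was observed in \cite[Example~1.1]{APR} that locality fails for the divergence, because of Alberti's Lusin-type theorem~\cite{Alberti}. We transfer Alberti's construction to the wave operator $P_0$, with an arbitrarily small loss of H\"older regularity. For small $\epsilon>0$ this example can be followed through a long but finite range of scales, during which the measure stays comparable to the Lebesgue measure. Afterwards the field is too large relative to the density. We restore the balance by concentrating part of the mass along thin tubes, at a cost that is independent of $\epsilon$, and start again. As for Wolff's snowflakes~\cite{Wolff}, the dimension of the limit is estimated by a law of large numbers.

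Section~\ref{secPoincare} contains the Poincar\'e inequality and Section~\ref{secDrop} the proof of Theorem~\ref{thmDrop}. The example for the wave operator is built in Section~\ref{secWave} and the concentration step in Section~\ref{secStep}. They are combined in Section~\ref{secSharp} to prove Theorem~\ref{thmSharp}. In Section~\ref{secApplications} we return to the Laplacian, and we give a version of Theorem~\ref{thmDrop} for the Dirichlet problem in an arbitrary open set, where no measure need exist.

\section{A Poincar\'e inequality with small constant}\label{secPoincare}

In this section $u\in L^1\loc(\Omega;\R^M)$ is arbitrary. For measurable $E\subset\Omega$, let
\[
[u]_E\vcentcolon=\int_E\int_E\frac{|u(x)-u(y)|}{|x-y|^{N+\frac12}}\dif x\dif y\in[0,\infty].
\]
This quantity is superadditive on disjoint sets. If $E\Subset\Omega$ is a ball or a cube and $u_E$ is the average of $u$ on $E$, then
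\begin{equation}\label{eqPoincare}
\int_E|u-u_E|\le C(\diam E)^{\frac12}[u]_E.
\end{equation}
Constants here depend only on $N$. We set
\[
r_n\vcentcolon=2^{-n}/6,\qquad\kappa\vcentcolon=6\sqrt N,\qquad\gamma\vcentcolon=N-\tfrac14.
\]

\begin{proposition}\label{propPoincare}
For every $0<\eta<1$ there exist $\delta>0$, depending only on $N$ and $\eta$, and a Borel set $S$ with $\dim S\le N-\delta$ such that, for every $x\in Z(u)\setminus S$, the inequality
\begin{equation}\label{eqSmall}
\int_{B_{r_n}(x)}|u|\le\eta\,r_n^{\frac12}\,[u]_{B_{\kappa r_n}(x)}
\end{equation}
holds for a set of positive integers $n$ of lower density at least $1-\eta$.
\end{proposition}

Cubes in this section are half-open, and $\ell(Q)$ is the side-length of $Q$. We call $Q$ \emph{full} if every covering of $Z(u)\cap Q$ by dyadic subcubes $R$ of $Q$ satisfies
\[
\sum_R\ell(R)^\gamma>\tfrac12\ell(Q)^\gamma.
\]
The first lemma is a standard type of capacitary inequality.

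\begin{lemma}\label{lemFull}
If $Q\Subset\Omega$ is full, then $\int_Q|u|\le C\ell(Q)^{\frac12}[u]_Q$.
\end{lemma}

\begin{proof}
By scaling we take $\ell(Q)=1$, and by \eqref{eqPoincare} it suffices to estimate $|u_Q|$. Given $x\in Z(u)\cap Q$, let $R_j$ be the dyadic subcube of side $2^{-j}$ that contains $x$. Since $u_{R_j}\to0$,
\[
|u_Q|\le\sum_{j=0}^\infty|u_{R_{j+1}}-u_{R_j}|\le C\sum_{j=0}^\infty2^{-j/4}\,\frac{[u]_{R_j}}{\ell(R_j)^\gamma}.
\]
Thus $x$ lies in a dyadic subcube $R$ with $|u_Q|\ell(R)^\gamma\le C'[u]_R$. The maximal such cubes are disjoint and cover $Z(u)\cap Q$. Summing over them, we get $\frac12|u_Q|\le C'[u]_Q$.
\end{proof}

Given an integer $m\ge1$, we call $Q$ \emph{thick} if all its $2^{mN}$ dyadic subcubes of side $2^{-m}\ell(Q)$ are full. By Lemma~\ref{lemFull} and superadditivity, a thick cube $Q\Subset\Omega$ satisfies
\begin{equation}\label{eqThick}
\int_Q|u|\le C2^{-m/2}\ell(Q)^{\frac12}[u]_Q.
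\end{equation}

\begin{lemma}\label{lemCount}
There exists $\tau>0$, depending only on $N$ and $m$, with the following property. Let $Q^0$ be a cube of side $1$, let $Q^n(x)$ be its dyadic subcube of side $2^{-n}$ containing $x$, and let $0<\beta<1$. The points $x\in Z(u)\cap Q^0$ for which
\[
\{n: Q^n(x)\text{ is not thick}\}
\]
has upper density greater than $\beta$ form a set of dimension at most $N-\beta\tau$.
\end{lemma}

\begin{proof}
Choose $0<\tau\le\frac14$ with $2^{m\tau}(1-2^{-mN-1})\le1$. We build a weighted tree of cubes with root $Q^0$.

If $Q$ is thick, its successors are its $2^N$ children, each with weight $2^{-N}$. Otherwise, select a subcube $Q'$ of side $2^{-m}\ell(Q)$ that is not full, and a disjoint dyadic covering of $Z(u)\cap Q'$ with $\sum\ell(R)^\gamma\le\frac12\ell(Q')^\gamma$. The successors of $Q$ are then the cubes of this covering and the other $2^{mN}-1$ subcubes of side $\ell(Q')$. A successor $R$ receives the weight $(\ell(R)/\ell(Q))^{N-\tau}$. As $N-\tau\ge\gamma$, these weights add up to at most
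\[
2^{-m(N-\tau)}\bigl(2^{mN}-1+\tfrac12\bigr)\le1.
\]

Let $w(R)$ be the product of the weights along the path from $Q^0$ to $R$. Then $\sum w(R)\le1$ for every disjoint family of cubes of the tree. If $\ell(R)=2^{-n'}$ and $g$ of the ancestors of $R$ in the tree are thick, then
\[
w(R)=2^{-n'N+\tau(n'-g)}.
\]

Every $x\in Z(u)\cap Q^0$ belongs to the cubes of an infinite branch. If $x$ is as in the statement, there are arbitrarily large $n$ such that at most $(1-\beta)n$ of the cubes $Q^0(x),\dots,Q^{n-1}(x)$ are thick. Let $R$ be the first cube of the branch with $\ell(R)=2^{-n'}\le2^{-n}$. Its ancestors are in this list, so $g\le(1-\beta)n'$ and
\[
w(R)\ge\ell(R)^{N-\beta\tau}.
\]
For any $n_0$, the maximal cubes of the tree that satisfy this inequality and have side at most $2^{-n_0}$ thus cover the set in question. Its $\cH^{N-\beta\tau}$ measure is therefore finite.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propPoincare}]
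Choose $m$ so that the constant in \eqref{eqThick} satisfies $\sqrt6\,C2^{-m/2}\le\eta$. Apply Lemma~\ref{lemCount} with $\beta=2^{-N}\eta$ to the unit cubes of the $2^N$ grids $\Z^N+a$, where $a\in\{0,\frac13\}^N$. The union of the exceptional sets is contained in a Borel set $S$ of dimension at most $N-\beta\tau$.

Let $x\in Z(u)\setminus S$. For a set of $n$ of lower density at least $1-\eta$, the dyadic cube of side $2^{-n}$ containing $x$ is thick in each of the $2^N$ grids. The distance between $2^{-n}\Z$ and $2^{-n}\Z+\frac13$ is $2r_n$. Choosing each coordinate of $a$ separately, we find among these cubes one with
\[
B_{r_n}(x)\subset Q\subset B_{\kappa r_n}(x).
\]
For large $n$, \eqref{eqSmall} now follows from \eqref{eqThick}.
\end{proof}

We shall also need a well-known fact on Lebesgue points.

\begin{lemma}\label{lemLebesgue}
If $[u]_\Omega<\infty$, then the points of $\Omega$ that are not Lebesgue points of $u$ form a set of dimension at most $N-\frac14$.
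\end{lemma}

\begin{proof}
By Vitali's covering lemma and superadditivity, the set of $x$ such that $[u]_{B_r(x)}>r^\gamma$ for arbitrarily small $r$ has finite $\cH^\gamma$ measure. At any other point, \eqref{eqPoincare} gives $\fint_{B_r(x)}|u-u_{B_r(x)}|\le Cr^{1/4}$ for small $r$. The averages then converge and $x$ is a Lebesgue point.
\end{proof}

\section{Proof of Theorem~\ref{thmDrop}}\label{secDrop}

Let $\mu=Au$. Given $x\in\Omega$, we follow the decay of
\[
\Psi(r)\vcentcolon=\frac1{r^k}\int_{B_r(x)}|u|+|\mu|(B_r(x)).
\]
In this section, constants depend only on $N$, $k$, $M$, $M'$ and $\Lambda$. Ellipticity enters only through an interior estimate.

\begin{lemma}\label{lemInterior}
For every $x\in\Omega$ and every sufficiently small $r>0$,
\[
r^{\frac12-k}[u]_{B_r(x)}\le C\Psi(2r).
\]
\end{lemma}

\begin{proof}
Let $w(z)=u(x+rz)$ in $B_2$, extended by zero, and let
\[
A_r=\sum_{|\beta|\le k}r^{k-|\beta|}a_\beta(x+rz)\partial^\beta.
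\]
The assertion is equivalent to
\begin{equation}\label{eqInterior}
[w]_{B_1}\le C\bigl(\|w\|_{L^1(B_2)}+|A_rw|(B_2)\bigr).
\end{equation}
For small $r$, any fixed number of derivatives of the coefficients of $A_r$ are bounded in $B_2$ by an admissible constant.

We use the calculus of pseudodifferential operators in \cite[Chapter~VI, \S\S3--4]{Stein}. Take $\chi,\chi'\in C_c^\infty(B_2)$ with $\chi=1$ in $B_1$ and $\chi'=1$ near the support of $\chi$. Let $a(z,\xi)$ be the principal symbol of $A_r$, and let $T$ be the operator with symbol $\chi(a^*a)^{-1}a^*$, cut off smoothly near $\xi=0$. Then $T$ has order $-k$, the remainder $T'=\chi-T\chi'A_r$ has order $-1$, and
\[
\chi w=T(\chi'A_rw)+T'w.
\]
Both operators have order at most $-1$ and $N\ge2$, so their kernels satisfy
\begin{equation}\label{eqKernel}
|K(z,z')|\le C|z-z'|^{1-N},\qquad|\nabla_zK(z,z')|\le C|z-z'|^{-N}.
\end{equation}
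It follows that $\int_{B_1}|K(z+h,z')-K(z,z')|\dif z\le C|h|\log(4/|h|)$ for $|h|\le2$. Hence $[K(\cdot,z')]_{B_1}\le C$, and integration in $z'$ gives \eqref{eqInterior}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmDrop}]
By the Besicovitch differentiation theorem, $|\mu|$-almost every $x$ satisfies
\begin{equation}\label{eqDensity}
\liminf_{r\to0}\frac{|\mu|(B_r(x))}{r^N}>0
\end{equation}
and admits a unit vector $e\in\R^{M'}$ such that
\begin{equation}\label{eqPolar}
\bigl|\mu-e|\mu|\bigr|(B_r(x))=o\bigl(|\mu|(B_r(x))\bigr)\quad\text{as $r\to0$.}
\end{equation}
Let $S$ and $\delta$ be given by Proposition~\ref{propPoincare}, for a value of $\eta$ chosen below. It suffices to show that no $x\in Z(u)\setminus S$ has both properties. Suppose that $x$ does. Let $h$ be the least integer with $\Theta\vcentcolon=2^h\ge4\kappa$, and let $\rho_j=r_{hj}/2$, so that $\rho_{j-1}=\Theta\rho_j$.

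\begin{Claim}
If $j$ is large and \eqref{eqSmall} holds for $n=hj$, then $\Psi(\rho_j)\le C_1\eta\,\Psi(\rho_{j-1})$.
\end{Claim}

\begin{proof}[Proof of the Claim]
Write $r=2\rho_j$. By \eqref{eqSmall} and Lemma~\ref{lemInterior},
\[
\frac1{r^k}\int_{B_r(x)}|u|\le C\eta\,\Psi(2\kappa r)\le C'\eta\,\Psi(\rho_{j-1}).
\]
Take $\zeta\in C_c^\infty(B_r(x))$ with $0\le\zeta\le1$, $\zeta=1$ in $B_{\rho_j}(x)$ and $|D^i\zeta|\le Cr^{-i}$ for $i\le k$. By \eqref{eqPolar} and the equation $Au=\mu$, for small $r$ we have
\[
|\mu|(B_{\rho_j}(x))\le\int\zeta e\cdot\dif\mu+\eta|\mu|(B_r(x))\le\frac C{r^k}\int_{B_r(x)}|u|+\eta\,\Psi(\rho_{j-1}).
\]
The two estimates prove the Claim.
\end{proof}

For the other large $j$ we have the trivial bound $\Psi(\rho_j)\le\Theta^k\Psi(\rho_{j-1})$. Choose $\eta$ such that
\[
h\eta\le\tfrac13\quad\text{and}\quad C_1\eta\le\Theta^{-2(k+N+1)}.
\]
Inequality \eqref{eqSmall} fails for at most $(\eta+o(1))hJ$ integers $n\le hJ$. For large $J$, the Claim thus applies to at least half of the indices $j\le J$. Therefore
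\[
|\mu|(B_{\rho_J}(x))\le\Psi(\rho_J)=O\bigl(\Theta^{kJ}(C_1\eta)^{J/2}\bigr)=O(\rho_J^{N+1}),
\]
which contradicts \eqref{eqDensity}.
\end{proof}

\section{Failure of locality for the wave operator}\label{secWave}

We now work in $\R^3$, with coordinates $x=(y,t)\in\R^2\times\R$ and $\Box=\Delta_y-\partial_t^2$. To keep $P_\epsilon u$ real, we shall take $u=(\Box+\imath\epsilon\partial_t^2)\psi$ with $\psi$ real. Then
\begin{equation}\label{eqL}
P_\epsilon u=L\psi,\qquad L\vcentcolon=\Box^2+\epsilon^2\partial_t^4=\Delta_y^2-2\Delta_y\partial_t^2+(1+\epsilon^2)\partial_t^4.
\end{equation}
We therefore need a counterexample to locality for $\Box^2$. Set
\[
Q_0\vcentcolon=[-\tfrac12,\tfrac12]^3\quad\text{and}\quad q(y,t)\vcentcolon=|y|^4/64,
\]
so that $\Box^2q=Lq=1$. We denote by $\|\cdot\|_{3,\alpha}$ the norm of the space of bounded $C^{3,\alpha}$ functions on all of $\R^3$.

\begin{proposition}\label{propWave}
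For all $\alpha,\eta\in(0,1)$ there is a real function $\phi_*$ such that $\|\phi_*\|_{3,\alpha}<\infty$, the distribution $\Box^2\phi_*$ is a continuous function with $|\Box^2\phi_*|\le\eta$, and
\[
D^3(q+\phi_*)=0\quad\text{on a subset of $Q_0$ of measure at least $1-\eta$.}
\]
\end{proposition}

In particular, $u=\Box(q+\phi_*)$ is of class $C^{1,\alpha}$ and $\Box u$ is continuous and positive, while $\nabla u$ vanishes on a set of positive measure.

Let $J\phi(x)$ be the cubic form $h\mapsto\frac16D^3\phi(x)[h,h,h]$. To a vector $w\in\R^2$ we associate the cubic form
\[
p_w(y,t)\vcentcolon=(w\cdot y)|y|^2.
\]
At a point $(y_0,t_0)$ we have $Jq=\frac1{16}p_{y_0}$. We fix $\alpha\in(0,1)$ and study which planar fields can be produced in this form.

\begin{definition}
A family of maps $F:\R^2\to\R^2$ is \emph{attainable} if there exists $K\ge1$ such that, for every $F$ in the family and every $\lambda\ge4$, there is a real function $\phi$ with $\Box^2\phi$ continuous,
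\[
\|\phi\|_{3,\alpha}\le K\lambda^K,\qquad|\Box^2\phi|\le K/\lambda,
\]
and
\[
\bigl|\{(y,t)\in B_R(0):J\phi(y,t)\ne p_{F(y)}\}\bigr|\le KR^3/\lambda\quad\text{for every $R\ge1$.}
\]
\end{definition}

Attainable maps can be superposed. Let $F=\sum_jc_jF_j(\cdot/s_j)$, where the $F_j$ belong to an attainable family and $0<s_j\le1$. Let $\phi_j$ correspond to $F_j$ and to a parameter $\lambda_j\ge4$. For $\phi=\sum_jc_js_j^3\phi_j(\cdot/s_j)$, the three quantities in the definition are bounded respectively by
\begin{equation}\label{eqSum}
K\sum_j|c_j|s_j^{-\alpha}\lambda_j^K,\qquad K\sum_j\frac{|c_j|}{s_j\lambda_j},\qquad KR^3\sum_j\frac1{\lambda_j},
\end{equation}
provided these series converge.

The starting point is given by shear fields. We write $\nu^\perp=(-\nu_2,\nu_1)$.

\begin{lemma}\label{lemShear}
The maps $F(y)=a(\nu\cdot y)\nu^\perp$, where $|\nu|=1$, $|a|\le1$ and $a$ is constant on each interval $[i,i+1)$ with $i\in\Z$, form an attainable family.
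\end{lemma}

\begin{proof}
After a rotation in $y$, we have $\nu=(1,0)$ and $p_{\nu^\perp}=y_2|y|^2$. Consider the linear forms $\omega_\theta=t+y_1\cos\theta+y_2\sin\theta$. The mean of $\omega_\theta^3\sin\theta$ over the circle is $\frac38(y_2|y|^2+4t^2y_2)$. This function of $\theta$ is a trigonometric polynomial of degree $4$, so its mean can be computed on the five angles $\theta_i=2\pi i/5$. Hence
\[
y_2|y|^2=\frac8{15}\sum_{i=0}^4\omega_{\theta_i}^3\sin\theta_i+t(t-y_2)^2-t(t+y_2)^2.
\]
By linearity, it suffices to construct $\phi$ with the cubic form $y_2|y|^2$ replaced by $\zeta\omega^2$, where $\omega=\omega_\theta$ and
\[
\text{either (i) $\zeta=\omega$,}\qquad\text{or (ii) $\zeta=t$ and $\cos\theta=0$.}
\]

Let $Y=\cos\theta\,\partial_{y_1}+\sin\theta\,\partial_{y_2}-\partial_t$, so that $Y\omega=0$. For smooth $b$ and $h$, one has $\Box(b\,h(\omega))=(\Box b)h(\omega)+2(Yb)h'(\omega)$. Thus
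\begin{equation}\label{eqWKB}
\Box^2\bigl(b\,h(\omega)\bigr)=(\Box^2b)h(\omega)+4(Y\Box b)h'(\omega)+4(Y^2b)h''(\omega).
\end{equation}
Let $\tilde a$ be a mollification of $a$ at scale $1/\lambda$. Let $W$ be a smooth $1$-periodic function with $W(z)=z$ for $|z|\le\frac12-\frac1\lambda$ and $|W^{(j)}|\le C_j\lambda^j$ for $j\ge0$. Set $W_\tau(z)=\tau W(z/\tau)$. We take
\[
\phi=b\,h(\omega),\qquad b=\tilde a(y_1)W_\tau(\zeta),\qquad h=W_{\tau'}^2,
\]
where $\tau'=\lambda^{-21}$, and $\tau=\lambda^{-5}$ in case (i), $\tau=\lambda^5$ in case (ii).

In case (i), $Y^2b=\cos^2\theta\,\tilde a''(y_1)W_\tau(\omega)$. In case (ii), $Y^2b=\tilde a(y_1)W_\tau''(t)$. Hence $|Y^2b|\le C\lambda^{-3}$ in both cases. Moreover,
\[
\|b\|_{C^4}\le C\lambda^{19},\qquad|h|+|h'|\le C\lambda^{-20},\qquad|h''|\le C\lambda^2.
\]
By \eqref{eqWKB}, $|\Box^2\phi|\le C/\lambda$. The $C^4$ norm of $\phi$ is bounded by a constant times a fixed power of $\lambda$.

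Remove the slabs where $y_1$ is within $1/\lambda$ of $\Z$, and those where $\zeta/\tau$ or $\omega/\tau'$ is within $1/\lambda$ of $\Z+\frac12$. Near any other point, $\tilde a=a$ is constant and $\phi=a(\zeta-c)(\omega-c')^2$ for some constants $c,c'$. There we have $J\phi=a\,\zeta\omega^2$, as required.

The slabs occupy a volume at most $CR^3/\lambda$ in $B_R(0)$ for $R\ge1$. This also holds for the long period $\tau=\lambda^5$. Indeed, those slabs miss $B_R(0)$ unless $R\ge\tau/4$, and in that case at most $CR/\tau$ of them, each of width $2\tau/\lambda$, meet the ball.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propWave}]
We apply \eqref{eqSum} three times.

\smallskip
\emph{Step 1. The maps $a(\nu\cdot y)\nu^\perp$ with $|\nu|=1$, $|a|\le1$ and $a$ $1$-Lipschitz form an attainable family.}
Taking successive differences of the functions $a(2^{-j}\lfloor2^jz\rfloor)$, we write $a(z)=\sum_{j\ge0}2^{-j}a_j(2^jz)$ with $a_j$ as in Lemma~\ref{lemShear}. We use \eqref{eqSum} with $c_j=s_j=2^{-j}$ and $\lambda_j=(j+1)^2\lambda$. The first series converges because $\alpha<1$.

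\smallskip
Let $F_0$ be the $\Z^2$-periodic map with $F_0(y)=y$ on $[-\frac12,\frac12)^2$. The periodic map $F_1=F_0-\frac13F_0(3\,\cdot)$ is constant on each of the nine squares of side $\frac13$ that make up this cell.

\smallskip
\emph{Step 2. The map $F_1$ is attainable.}
Given $\lambda$, cut off a linear stream function of $F_1$ near the boundary of each of these squares. This gives a smooth periodic stream function whose field $V$ equals $F_1$ outside the $1/\lambda$-neighborhood of the boundaries, and satisfies $\|V\|_{C^m}\le C_m\lambda^{m+1}$ for every $m$. Its Fourier series has the form
\[
V(y)=\sum_{n\in\Z^2\setminus\{0\}}c_n\cos(2\pi n\cdot y+\vartheta_n)\frac{n^\perp}{|n|},\qquad|c_n|\le C_m\lambda^{m+1}|n|^{-m}.
\]
Let $K$ be the constant from Step~1 and fix an integer $m\ge3K+4$. With $s_n=1/(2\pi|n|)$ and $\lambda_n=\lambda^{m+2}|n|^3$, the quantities \eqref{eqSum} are at most
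\[
C\lambda^{m+1+K(m+2)},\qquad C/\lambda,\qquad CR^3/\lambda.
\]
The set of $(y,t)\in B_R(0)$ with $V(y)\ne F_1(y)$ also has volume at most $CR^3/\lambda$.

\smallskip
\emph{Step 3. Conclusion.}
Since $F_0=\sum_{j\ge0}3^{-j}F_1(3^j\,\cdot)$, the choice $c_j=s_j=3^{-j}$ and $\lambda_j=(j+1)^2\lambda$ shows that $F_0$ is attainable. Let $\phi$ correspond to $F_0$ and to a large $\lambda$. As $Jq=\frac1{16}p_{F_0}$ in the interior of $Q_0$, the function $\phi_*=-\phi/16$ has the required properties.
\end{proof}

We need a smooth and compactly supported version of this example. From now on cubes are closed, and a \emph{triadic subcube} of a cube is obtained by repeated subdivision into $27$ equal parts.

\begin{corollary}\label{corRun}
For every $0<\eta<1$ there exist $C_\eta\ge1$ and a triadic subcube $Q_*\subset\frac12Q_0$ of $Q_0$ with the following property. For every sufficiently small $r>0$, there are a real function $\phi\in C_c^\infty(\frac12Q_0)$ and a set $E\subset Q_*$ with $|E|\ge(1-\eta)|Q_*|$ such that
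\begin{enumerate}[\rm(a)]
\item $|\Box^2\phi|\le\frac14$;
\item $|D^3\phi|+r^\eta|D^4\phi|+r^{1+\eta}|D^5\phi|\le C_\eta$;
\item $|D^4\phi|+|D^5\phi|\le C_\eta$ outside $Q_*$;
\item $|D^3(q+\phi)|\le C_\eta r^{1-\eta}$ on $E$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\phi_*$ from Proposition~\ref{propWave} with $\alpha=1-\eta$ and with $\eta/12$ in place of $\eta$. Its mollification $\phi_r$ at scale $r\le1$ satisfies $|\Box^2\phi_r|\le\frac1{12}$, estimate (b), and $\|\phi_r-\phi_*\|_{C^3}\le C_\eta r^{1-\eta}$.

Let $\chi_1\in C_c^\infty(\Int Q_0)$ take values in $[0,1]$ and equal $1$ on an open set of measure at least $1-\eta/2$. For $r\le r_0$, set
\[
\Phi=\phi_{r_0}+\chi_1(\phi_r-\phi_{r_0}).
\]
Then $|\Box^2\Phi|\le\frac1{12}+C_\eta r_0^{1-\eta}\le\frac16$, for a suitable $r_0$ depending only on $\eta$.

Next let $\chi_2\in C_c^\infty(\frac12Q_0)$ take values in $[0,1]$ and equal $1$ on $\frac13Q_0$. For a negative integer power $b$ of $3$, set
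\[
\phi(x)=\chi_2(x)\,b^4\Phi(x/b),\qquad Q_*=bQ_0.
\]
Since $\|\Phi\|_{C^3(\R^3)}\le C_\eta$, we have $|\Box^2\phi|\le\frac16+C_\eta b$. We fix $b$, depending only on $\eta$, so that (a) holds. Properties (b) and (c) are then immediate. Finally, $b^4q(x/b)=q(x)$. Hence (d) holds on the set $E$ of those $x$ such that $\chi_1=1$ near $x/b$ and $D^3(q+\phi_*)(x/b)=0$.
\end{proof}

\section{Concentration of mass along lines}\label{secStep}

Let $L$ be the operator in \eqref{eqL}, with $0<\epsilon\le1$. In this section and the next, $C$ and $c$ denote positive absolute constants, and $\approx$ means equality up to such factors. Constants $C_\eta$ depend only on $\eta$. It is essential that none of them depends on $\epsilon$.

\begin{definition}
Let $\psi$ be a smooth real function on a cube $Q$ of side $\ell$, and let $f=L\psi$. The cube is \emph{regular} for $\psi$ if
\[
f>0\quad\text{and}\quad\ell|\nabla f|\le f\quad\text{in $Q$.}
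\]
Its \emph{density} is then $m=\min_Qf$. Its \emph{defect} is the least $X\ge1$ such that
\begin{equation}\label{eqDefect}
|D^j\psi|\le\e^Xm\,\ell^{4-j}\quad\text{in $Q$, for $j=3,4,5$.}
\end{equation}
\end{definition}

On a regular cube, $m\le f\le\e^{\sqrt3}m\le6m$. Regularity and the defect are invariant under translations and dilations, multiplication of $\psi$ by a positive constant, and addition of a polynomial of degree at most $2$.

The next proposition is one step of the construction. It decreases a large defect by a fixed proportion, while the new defect that it creates is small compared with the number of scales that it crosses.

\begin{proposition}\label{propStep}
There exist absolute constants $0<c<1<C$ with the following property. For every $0<\eta<1$ there are $U,U',\epsilon_0>0$ such that the following holds for $0<\epsilon\le\epsilon_0$.

Let $Q$ be regular for $\psi$, with side $\ell$, density $m$ and defect $X$. There exist a real function $\psi'$ with $\psi'-\psi\in C_c^\infty(\Int Q)$, and a finite partition of $Q$ into proper triadic subcubes that are regular for $\psi'$. If a cube $Q'$ of the partition is drawn with probability $\int_{Q'}L\psi'/\int_QL\psi$, then its side $\ell'$, density $m'$ and defect $X'$ satisfy
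\begin{gather}
\log(m'/m)\le CX,\label{eqStepDensity}\\
\E\min\{\log(\ell/\ell'),U'\}\ge cU,\label{eqStepScale}\\
\E X'\le(1-c)X+C\eta U,\qquad\E(X')^2\le(1-c)X^2+U'.\label{eqStepDefect}
\end{gather}
\end{proposition}

The probabilities add up to $1$ because $\psi'-\psi$ has compact support.

\begin{proof}
We may assume that $Q=Q_0$ and $m=1$, so that $1\le f\le6$ and $|\nabla f|\le6$. We use three small absolute constants $c_1$, $s$, $c_2$, chosen in this order, where $s$ is a power of $3$. Let $\rho$ and $\sigma$ be the largest integer powers of $3$ such that
\[
\rho\le c_2\e^{-2X}\quad\text{and}\quad\sigma\le1/\log(1/\rho).
\]
Then $\rho\le\frac19$, $\sigma\le\frac13$ and $\log(1/\sigma)\le\log X+C$.

\smallskip
\emph{Step 1. The tubes.}
Let $H_\rho$ be the smooth radial function on $\R^2$ with
\[
H_\rho(0)=0,\qquad\nabla H_\rho(z)=\frac z2\int_0^1\log(\rho^2+\tau|z|^2)\dif\tau.
\]
It satisfies
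\[
\Delta H_\rho=\log(\rho^2+|z|^2),\qquad\Delta^2H_\rho=\frac{4\rho^2}{(\rho^2+|z|^2)^2}.
\]
Write $d=\rho+|z|$. The derivatives of order $j\ge1$ of the integrand are $O(d^{-j})$, uniformly in $\tau$. Hence, for $|z|\le1$,
\begin{equation}\label{eqProfile}
|D^jH_\rho|\le C\log(2/d)\quad(j\le2),\qquad|D^jH_\rho|\le Cd^{2-j}\quad(3\le j\le5).
\end{equation}
Fix $\vartheta\in C_c^\infty(B_{1/3})$ equal to $1$ in $B_{1/4}$, and $\chi\in C_c^\infty(-\frac12,\frac12)$ equal to $1$ on $[-\frac16,\frac16]$, both with values in $[0,1]$. Since $\chi$ is smooth and nonnegative, $|\chi'|^2\le C\chi$. Set $G=\vartheta H_\rho$ and $w=\vartheta\Delta^2H_\rho$.

Divide $[-\frac12,\frac12]^2$ into squares of side $\sigma$. In the square with center $\bar y$, write $z=(y-\bar y)/\sigma$. Then $d$ becomes a $\sigma^{-1}$-Lipschitz function on $Q_0$ with $\rho\le d\le1$. Define
\[
g(y,t)=c_1\sigma^4\chi(t)G(z),\qquad\psi_1=\psi+g,\qquad f_1=L\psi_1.
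\]
We have $g\in C_c^\infty(\Int Q_0)$, and by \eqref{eqL}, $Lg=c_1(\chi w+h)$ with
\[
h=\chi(\Delta^2G-w)-2\sigma^2\chi''\Delta G+(1+\epsilon^2)\sigma^4\chi''''G.
\]
Here the derivatives of $G$ are taken in $z$, and $\Delta^2G-w$ vanishes for $|z|<\frac14$. By \eqref{eqProfile} and $\sigma\log(1/\rho)\le1$, we have, with derivatives now taken in $x$,
\begin{equation}\label{eqg}
|h|\le C,\qquad|\nabla h|\le\frac C{\sigma d},\qquad|D^jg|\le C\sigma^{4-j}d^{2-j}\quad(3\le j\le5).
\end{equation}
Also $|\nabla_yw|\le C(1+w)/(\sigma d)$ and, as $\sqrt w\le C/d$,
\[
|\chi'|w\le C\sqrt{\chi w}\sqrt w\le C(1+\chi w)/d.
\]
We fix $c_1$ so that $c_1|h|\le\frac12$. Then, with constants independent of $s$ and $c_2$,
\begin{equation}\label{eqf1}
f_1\approx1+\chi w\approx1+\frac{\chi\rho^2}{d^4},\qquad|\nabla f_1|\le\frac{Cf_1}{\sigma d}.
\end{equation}

\smallskip
\emph{Step 2. A Whitney partition.}
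Partition $Q_0$ into the maximal triadic subcubes $R$ with
\[
\ell(R)\le s\sigma\min_Rd.
\]
The partition is finite since $d\ge\rho$. By maximality and the Lipschitz bound for $d$, we have $\ell(R)\approx\sigma d$ at every point of $R$. By \eqref{eqf1}, these cubes are regular for $\psi_1$ if $s$ is small. From \eqref{eqDefect} and \eqref{eqg},
\[
\ell(R)^{j-4}|D^j\psi_1|\le\frac{C\e^X}{\sigma d}+\frac C{d^2}\le\frac{C'\e^X}{\sigma d^2}\quad\text{in $R$, for $3\le j\le5$.}
\]
Thus the defect of $R$ is at most
\begin{equation}\label{eqOffCore}
X+\log X+C+\log^+\frac1{d^2f_1},
\end{equation}
where the last term may be evaluated at any point of $R$.

\begin{Claim}
For every $\tau>0$, one has $\int_{\{d^2f_1\le\tau\}}f_1\le C\tau$.
\end{Claim}

Indeed, on this set \eqref{eqf1} gives $d^2\le C\tau$ and $d^2\ge\chi\rho^2/(C\tau)$. For fixed $t$, integration in $y$ amounts to integration in $z$ over a unit square. The term $1$ in \eqref{eqf1} contributes at most $C\tau$ by the first inequality. The other term contributes at most $C\tau$ by the second, because $\int_{\{d\ge a\}}d^{-4}\dif z\le\pi a^{-2}$ for $a>0$. This proves the Claim.

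It follows that the last term in \eqref{eqOffCore} is bounded in $L^2(f_1\dif x)$ by an absolute constant.

\smallskip
\emph{Step 3. The core cubes.}
We call $R$ a \emph{core cube} if it meets one of the lines $\{z=0\}$ and is contained in $\{|t|\le\frac16\}$. Since the subdivision is triadic, such a cube has side $s\sigma\rho$ and its center $x_R$ lies on the line. The core cubes have total volume $s^2\rho^2/3$, and $f_1\approx\rho^{-2}$ on them. They therefore carry a proportion at least $c_0$ of the mass, where $c_0>0$ is absolute.

For a core cube $R$, consider the rescaled function
\[
\tilde\psi(x)=\frac{\rho^2}{4c_1\ell(R)^4}\,\psi_1\bigl(x_R+\ell(R)x\bigr),\qquad x\in Q_0.
\]
We have $H_\rho(\rho z)=\rho^2H_1(z)+\frac12\rho^2|z|^2\log\rho$ and $H_1(z)=|z|^4/16+O(|z|^6)$. Up to a quadratic polynomial, the contribution of $g$ to $\tilde\psi$ is thus
\[
\frac{H_1(sy)}{4s^4}=q+O(s^2)\quad\text{in $C^5(Q_0)$.}
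\]
The contribution of $\psi$ has derivatives of orders $3$, $4$ and $5$ bounded by
\[
\frac{\rho^2\e^X}{4c_1\ell(R)}=\frac{\rho\,\e^X}{4c_1s\sigma}\le\frac{3\sqrt{c_2\rho}\,\log(1/\rho)}{4c_1s}\le\frac{\sqrt{c_2}}{c_1s}.
\]
Hence $\tilde\psi=p+q+v$, where $p$ is a polynomial of degree at most $2$ and $\|v\|_{C^5(Q_0)}$ can be made as small as we wish by choosing $s$ and then $c_2$. Fix $\chi_3\in C_c^\infty(\Int Q_0)$ equal to $1$ on $\frac12Q_0$. We choose $s$ and $c_2$ so that
\[
\|(1-\chi_3)v\|_{C^5(Q_0)}\le1\quad\text{and}\quad|L((1-\chi_3)v)|\le\tfrac18.
\]

Let $T$ be large, depending only on $\eta$, and take $Q_*$, $\phi$ and $E$ from Corollary~\ref{corRun} with $r=\e^{-T}$. Choose $\epsilon_0\le1$ so that $\epsilon_0^2|\partial_t^4\phi|\le\frac18$. In each core cube we replace $\tilde\psi$ by
\[
\tilde\psi'=p+q+(1-\chi_3)v+\phi.
\]
The change has compact support in $\Int Q_0$, so it preserves the mass of $R$. Moreover,
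\begin{equation}\label{eqCore}
\tfrac12\le L\tilde\psi'\le2.
\end{equation}
Scaling back, and keeping $\psi_1$ in the other cubes, we obtain $\psi'$.

We subdivide the core cubes further, describing the subdivision in the rescaled variables. By Corollary~\ref{corRun}(c), $Q_0\setminus Q_*$ can be divided into regular triadic cubes whose side depends only on $\eta$. Their defect is at most $C_\eta$.

In $Q_*$ we have $\tilde\psi'=p+q+\phi$ and $|\nabla L\tilde\psi'|\le C_\eta r^{-1-\eta}$. We divide $Q_*$ into equal regular triadic cubes, of side between $r^{1+\eta}/C_\eta$ and $r^{1+\eta}$. By Corollary~\ref{corRun}(b), their defect is at most $2T+C_\eta$. On those that meet $E$, properties (b) and (d) give $|D^3\tilde\psi'|\le C_\eta r^{1-\eta}$, so the defect is at most $2\eta T+C_\eta$.

\smallskip
\emph{Step 4. The estimates.}
By \eqref{eqf1} and \eqref{eqCore}, $m'\le C\rho^{-2}\le C\e^{4X}$. Since $X\ge1$, this gives \eqref{eqStepDensity}.

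Let $\beta=|Q_*|$ and $U=\beta T$. We take $T$ so large that the constants $C_\eta\ge1$ above are at most $\eta U$. Conditionally on $Q'$ lying in a core cube, \eqref{eqCore} shows that it comes from $Q_*$ with probability between $\beta/4$ and $4\beta$. It comes from a cube of $Q_*$ that misses $E$ with probability at most $4\eta\beta$. When it comes from $Q_*$, we have $\log(\ell/\ell')\ge T$. This proves \eqref{eqStepScale} for any $U'\ge T$.

With probability at most $1-c_0$, the cube $Q'$ lies outside the core cubes, and \eqref{eqOffCore} applies. Using the Claim, we get
\begin{align*}
\E X'&\le(1-c_0)X+\log X+C+C_\eta+16\eta\beta T,\\
\bigl(\E(X')^2\bigr)^{1/2}&\le\sqrt{1-c_0}\,X+\log X+C+C_\eta+2T.
\end{align*}
The term $\log X$ is bounded by a small multiple of $X$ plus a constant. The first line then gives the first inequality in \eqref{eqStepDefect}. The second takes the form $(\E(X')^2)^{1/2}\le(1-c)X+U''$, where $U''$ depends only on $\eta$. By convexity of the square, $\E(X')^2\le(1-c)X^2+(U'')^2/c$. We take $U'=\max\{T,(U'')^2/c\}$.
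\end{proof}

\section{Proof of Theorem~\ref{thmSharp}}\label{secSharp}

We first take $N=3$. Let $\eta$ be small and let $\epsilon\le\epsilon_0$. The cube $Q_0$ is regular for $\psi_0=q$, with density $1$. Applying Proposition~\ref{propStep} repeatedly in every cube, we obtain smooth real functions $\psi_n$ on $Q_0$ and nested finite partitions $\mathcal Q_n$ into cubes that are regular for $\psi_n$ and have side at most $3^{-n}$. Set $f_n=L\psi_n$. If $Q\in\mathcal Q_n$ and $n'\ge n$, then $\psi_{n'}-\psi_n$ vanishes near $\partial Q$. Hence
\begin{equation}\label{eqConserved}
\int_Qf_{n'}=\int_Qf_n\quad\text{and}\quad\int_QD^3\psi_{n'}=\int_QD^3\psi_n.
\end{equation}

By the first identity, there is a random decreasing sequence of cubes $Q_n\in\mathcal Q_n$ with $\Prob(Q_n=Q)=\int_Qf_n$. Let $x_\infty$ be their common point and let $\mu$ be its law. As the sides tend to zero uniformly, $f_n\dif x$ converges weakly to $\mu$ on $Q_0$. We denote by $\ell_n$, $m_n$ and $X_n$ the side, density and defect of $Q_n$ with respect to $\psi_n$.

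\begin{Claim}
There is an absolute constant $C_2$ such that, with $\theta=C_2\eta$, almost surely
\begin{equation}\label{eqGrowth}
m_{n+1}\le\ell_n^{-\theta}\quad\text{and}\quad\e^{X_n}m_n\le\ell_n^{-\theta}\quad\text{for all large $n$.}
\end{equation}
\end{Claim}

\begin{proof}[Proof of the Claim]
We use the strong law for martingales: the averages of a sequence of martingale differences that is bounded in $L^2$ tend to zero almost surely. The second inequality in \eqref{eqStepDefect} gives $\sup_n\E X_n^2<\infty$, so the law applies to $X_{n+1}-\E(X_{n+1}\mid Q_0,\dots,Q_n)$. By the first inequality in \eqref{eqStepDefect},
\[
\sum_{i=0}^nX_i\le X_0+(1-c)\sum_{i=0}^{n-1}X_i+C\eta Un+o(n).
\]
The law also applies to the bounded variables in \eqref{eqStepScale}, after subtracting their conditional expectations. Thus, almost surely,
\[
\limsup_{n\to\infty}\frac1n\sum_{i=0}^nX_i\le\frac{C\eta U}c\quad\text{and}\quad\liminf_{n\to\infty}\frac1n\log\frac1{\ell_n}\ge cU.
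\]
By \eqref{eqStepDensity}, both $\log m_{n+1}$ and $X_n+\log m_n$ are at most $C\sum_{i\le n}X_i$. The Claim follows, as $U$ cancels in the quotient.
\end{proof}

We fix $\eta$ so that $\theta<\min\{\delta,\frac14\}$, and estimate the dimension of $\mu$. Let $\mathcal G_j$ be the event that \eqref{eqGrowth} holds for all $n\ge j$. Let $r$ be smaller than the side of every cube in $\mathcal Q_j$, and suppose that $\mathcal G_j$ occurs and $x_\infty\in B_r(x)$. The first cube $Q_{n+1}$ of side at most $r$ is contained in $B_{3r}(x)$. Since $n\ge j$ and $\ell_n>r$, its density is at most $r^{-\theta}$. The cubes that can arise in this way have disjoint interiors, and each has probability at most $6r^{-\theta}$ times its volume. Hence
\begin{equation}\label{eqFrostman}
\Prob\bigl(\mathcal G_j\cap\{x_\infty\in B_r(x)\}\bigr)\le Cr^{3-\theta}.
\end{equation}
Since $\Prob(\mathcal G_j)\to1$, the measure $\mu$ vanishes on every Borel set of dimension less than $3-\theta$. In particular, $\mu(\partial Q_0)=0$.

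We next pass to the limit in $\psi_n$. As $\psi_n-q\in C_c^\infty(\Int Q_0)$ and $L$ is elliptic,
\[
D^3(\psi_n-q)=K*L(\psi_n-q).
\]
The Fourier transform of $K$ is smooth away from the origin and homogeneous of degree $-1$. Thus $K$ is smooth away from the origin and homogeneous of degree $-2$. It satisfies \eqref{eqKernel} with a constant depending on $\epsilon$, which is now fixed. Since $\|f_n-1\|_{L^1(Q_0)}\le2$, the sequence $(D^3\psi_n)$ is bounded in $W^{\frac12,1}(Q_0)$, as in the proof of Lemma~\ref{lemInterior}. This space embeds compactly in $L^1(Q_0)$. By the Poincar\'e inequality for $\psi_n-q$, a subsequence of $(\psi_n)$ converges in $W^{3,1}(\Omega)$ to a function $\psi$. We have
\[
L\psi=\mu\quad\text{in $\Omega$},\qquad[D^3\psi]_\Omega<\infty.
\]

By Lemma~\ref{lemLebesgue} and $\theta<\frac14$, the point $x_\infty$ is almost surely a Lebesgue point of $D^3\psi$. By \eqref{eqConserved}, \eqref{eqDefect} and \eqref{eqGrowth},
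\[
\biggl|\fint_{Q_n}D^3\psi\biggr|=\biggl|\fint_{Q_n}D^3\psi_n\biggr|\le\e^{X_n}m_n\ell_n\le\ell_n^{1-\theta}\longrightarrow0.
\]
The Lebesgue value is therefore zero, that is, $\mu(Z(D^3\psi))=1$. In view of \eqref{eqL}, the function $u=(\Box+\imath\epsilon\partial_t^2)\psi$ has all the required properties.

For $N>3$, regard $u$ as a function of $(x_1,x_2,x_N)$. Then $P_\epsilon u$ is the product of $\mu$ with the Lebesgue measure in the other variables, and is concentrated on $Z(\nabla u)$. By \eqref{eqFrostman}, it is an increasing limit of measures that give mass $O(r^{N-\theta})$ to balls of small radius $r$. It thus vanishes on Borel sets of dimension at most $N-\delta$.
\qed

\section{Two applications}\label{secApplications}

\subsection{The Laplacian and harmonic measure}
For the Laplacian, Theorem~\ref{thmDrop} strengthens the level-set statement of \cite[Theorem~1.1]{APR} as follows.

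\begin{corollary}\label{corLaplacian}
There exists $\delta_N>0$ such that, if $u\in L^1\loc(\Omega)$ and $\Delta u$ is a locally finite signed measure, then for every $\alpha\in\R$ and $e\in\R^N$ the restriction of $\Delta u$ to
\[
Z(u-\alpha)\cup Z(\nabla u-e)
\]
is carried by a set of dimension at most $N-\delta_N$.
\end{corollary}

\begin{proof}
For the first set, apply Theorem~\ref{thmDrop} with $A=\Delta$. For the second, recall that $\nabla u\in L^1\loc(\Omega;\R^N)$. The operator $A=(\Div,\curl)$ satisfies \eqref{eqElliptic} with $\Lambda=1$, and $A(\nabla u-e)=(\Delta u,0)$.
\end{proof}

Let $G$ be the Green function of a bounded domain, extended by zero. Away from the pole, $\Delta G$ is the harmonic measure. Every regular boundary point belongs to $Z(G)$, and the irregular points form a polar set, which has harmonic measure zero. Corollary~\ref{corLaplacian} thus gives Bourgain's theorem.

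\subsection{The Dirichlet problem for systems}
When the solution of a Dirichlet problem for a system is extended by zero, the resulting boundary distribution need not be a measure. The dimension drop survives in the form of a decay estimate, even with measurable coefficients.

\begin{proposition}\label{propDirichlet}
Let $D\subset\R^N$ be any open set, and let $u\in W_0^{1,2}(D;\R^M)$, extended by zero, be a weak solution of
\[
\Div(a\nabla u)=0\quad\text{in $D\cap\Omega$.}
\]
Assume that $a$ is measurable, with $|a\xi|\le\Lambda|\xi|$ and $a\xi\cdot\xi\ge|\xi|^2$ for all $\xi\in\R^{M\times N}$. For every $s>0$, there exist $\delta>0$, depending only on $N$, $M$, $\Lambda$ and $s$, and a set $S$ with $\dim S\le N-\delta$ such that
\[
\biggl(\fint_{B_r(x)}|u|^2\biggr)^{\frac12}=O(r^s)\quad\text{as $r\to0$, for every $x\in\Omega\setminus(D\cup S)$.}
\]
\end{proposition}

\begin{proof}
The extension by zero of a function in $W_0^{1,2}(D)$ has Lebesgue value zero outside $D$, except on a set of zero $W^{1,2}$ capacity, hence of dimension at most $N-2$; see \cite[Chapters~5, 6 and 9]{AdamsHedberg}. We may thus consider a point $x\in Z(u)$ outside the exceptional set of Proposition~\ref{propPoincare}.

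Let $\Phi(r)$ be the quantity to be estimated. Testing the equation with $\zeta^2u$, where $\zeta$ is a cutoff function, gives Caccioppoli's inequality
\[
r\biggl(\fint_{B_r(x)}|\nabla u|^2\biggr)^{\frac12}\le C\Phi(2r).
\]
We also have $[u]_{B_r(x)}\le Cr^{1/2}\int_{B_r(x)}|\nabla u|$. If \eqref{eqSmall} holds at $r=r_n$, we deduce that
\[
\fint_{B_r(x)}|u|\le C\eta\,\Phi(2\kappa r).
\]
By Sobolev's inequality, the $L^{2N/(N-1)}$ average of $u$ on $B_r(x)$ is at most $C\Phi(2\kappa r)$. Interpolating, we get
\[
\Phi(r)\le C\eta^{\frac1{N+1}}\Phi(2\kappa r).
\]
We now count scales as in Section~\ref{secDrop}, with the same radii $\rho_j$ and with $h\eta\le\frac13$. At the remaining scales we use $\Phi(\rho_j)\le\Theta^{N/2}\Phi(\rho_{j-1})$. For $\eta$ small enough in terms of $s$, this gives
\[
\Phi(\rho_J)=O\Bigl(\Theta^{NJ/2}\bigl(C\eta^{\frac1{N+1}}\bigr)^{J/2}\Bigr)=O(\rho_J^s).
\]
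The estimate for intermediate radii follows by inclusion of balls.
\end{proof}

\end{document}
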